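\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper]{geometry}
\newcommand{\bk}{\Bbbk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lw}{\triangleright}
\newcommand{\rw}{\triangleleft}
\DeclareMathOperator{\St}{St}
\theoremstyle{plain}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Word problems and Higman embeddings under periodicity]{Unsolvable word problems and Higman embeddings for finitely presented periodic groups and semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F10 (Primary), 20F50, 20M05, 16N40 (Secondary)}
\keywords{Word problem, periodic group, nil semigroup, nil algebra, Higman embedding}

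\begin{abstract}
For every prime $p$ we construct a finitely presented $p$-group, and a finitely presented nil $\F_p$-algebra, with unsolvable word problem. Both come from a version of Higman's embedding theorem that preserves periodicity: a finitely generated semigroup embeds in a finitely presented periodic (respectively, nil) semigroup if and only if it is recursively presented and periodic (respectively, nil). Bounded exponents remain bounded, and some finitely presented semigroup satisfying $x^5=0$ has unsolvable word problem.

As in the nil-Hecke algebras of Bhattacharya and Khare, our relations identify some words and kill others, and we work with the rewriting classes that survive. The new ingredient is a letter that expands into an arbitrarily long workspace without creating an element of infinite order.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

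\noindent\textit{In what follows, ``finitely presented'' refers to ordinary presentations, with no identity imposed beyond the finitely many relations. We write $S^1$ for a semigroup $S$ with an identity adjoined.}\medskip

A finite presentation can hide an arbitrary computation. By Novikov and Boone \cite{No,Bo}, some finitely presented group has unsolvable word problem. By Higman \cite{Hi}, every finitely generated recursively presented group embeds in a finitely presented one, and Murskii \cite{Mu} proved the same for semigroups. The usual proofs write the tape of a machine as a word, so that a long blank tape is a high power of an element of infinite order. We ask whether such elements can be avoided.
\begin{itemize}
\item Can a finitely presented periodic group, nil algebra or nil semigroup have unsolvable word problem?
\item Which semigroups embed in finitely presented periodic, or nil, semigroups?
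\end{itemize}

Even the existence of infinite examples is recent. Ivanov-Pogodaev and Kanel-Belov \cite{IK} solved a problem of Shevrin and Sapir by constructing an infinite finitely presented semigroup with $x^9=0$. In 2026, OpenAI \cite{OA} constructed an infinite-dimensional finitely presented nil $\F_2$-algebra and an infinite finitely presented periodic group; a companion manuscript gives a residually finite $2$-group. The relations of this semigroup and this algebra preserve length, so their word problems are solvable. So is that of any finitely presented residually finite group. To our knowledge both questions above have remained open, and we answer them here.

We use presentations of the following kind.

\begin{definition}
A \emph{rule system} consists of a finite alphabet, a set of \emph{rules} $u=v$, and a set of \emph{killed words}, where all the words involved have length one or two. It presents the semigroup with zero in which the rules hold and the killed words equal $0$.
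\end{definition}

The nil-Hecke algebras of Bhattacharya and Khare \cite{BK} are presented in the same way, with longer words: some braid relations are kept, while the other braid words and a power of each generator are killed. Their method is to decide which words survive by examining whole rewriting classes. They certify infinite dimension by modules drawn as diagrams with a directed cycle, and going round the cycle gives a monomial that is not nilpotent \cite[Section 6]{BK}. We also examine rewriting classes, but our certificate is a family of words that encodes a copy of itself.

\subsection{An embedding theorem}
Our first result embeds a semigroup without adding any new behaviour of powers.

\begin{utheorem}\label{TA}
Let $P$ be a semigroup with zero that has a recursively enumerable presentation on finitely or countably many generators. There is a finitely presented semigroup with zero $S$ and a computable, zero-preserving embedding $P\subset S$ with the following property. For every $x\in S$ there are $y\in P$ and $\alpha,\beta\in S^1$ such that
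\[
x^{j+3}=\alpha\,y^j\,\beta\qquad\text{for all } j\geqslant1.
\]
\end{utheorem}

\begin{cor}\label{Cor}\hfill
\begin{enumerate}
\item A finitely generated semigroup embeds in a finitely presented periodic (respectively, nil) semigroup if and only if it is recursively presented and periodic (respectively, nil).
\item Let $a,b\geqslant1$. A single finitely presented semigroup satisfying $x^{a+3}=x^{a+b+3}$ contains every finitely generated recursively presented semigroup satisfying $x^a=x^{a+b}$. The same holds for the identities $x^{a+3}=0$ and $x^a=0$.
\end{enumerate}
\end{cor}

For example, the free Burnside groups of finite rank and exponent $b$ all lie in one finitely presented semigroup satisfying $x^4=x^{b+4}$.

\subsection{Unsolvable word problems}
Write $\bk_0[S]$ for the contracted semigroup algebra, which has the nonzero elements of $S$ as a basis.

\begin{utheorem}\label{TB}
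There is a finitely presented semigroup with zero $S$ such that:
\begin{enumerate}
\item $S$ satisfies $x^5=0$;
\item no algorithm decides whether a given word equals $0$ in $S$;
\item for every commutative ring $\bk$ of prime characteristic, every square matrix over $\bk_0[S]$ is nilpotent.
\end{enumerate}
In particular, $(\F_p)_0[S]$ is a finitely presented nil algebra with unsolvable word problem.
\end{utheorem}

Our last result is the Novikov--Boone theorem for torsion groups.

\begin{utheorem}\label{TC}
For every prime $p$ there is a finitely presented group with unsolvable word problem in which the order of every element is a power of $p$.
\end{utheorem}

\begin{remark}
We do not know whether the loss of $3$ in the exponent in Corollary~\ref{Cor} can be removed. We claim no bound on the exponent in Theorem~\ref{TC}, and no embedding theorem for periodic groups into periodic groups.
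\end{remark}

\subsection*{Organization}
Section~\ref{S2} discusses earlier constructions and records a word basis. Section~\ref{S3} defines a tower of rule systems, and Section~\ref{S4} compares consecutive levels. The three remaining sections prove the three theorems.

\section{Earlier constructions, and a word basis}\label{S2}

There is a substantial theory of groups and semigroups that are finitely presented \emph{inside} a periodic variety; see the survey \cite{KS}. It includes unsolvable word problems \cite{Kh} and a Higman embedding theorem \cite{Ol} for Burnside varieties of groups. There the identity supplies infinitely many relations. With ordinary presentations, Olshanskii and Sapir \cite{OS} obtained torsion-by-cyclic groups, which have elements of infinite order.

The closest work to ours is \cite{OA}, and we take several ideas from it:
\begin{itemize}
\item a tower of growing alphabets, each simulated by the one below, with machines that lock the blocks they work on;
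\item palettes of permutable colours, and the matrix argument that makes them cancel;
\item the passage from a nil algebra to a Steinberg group.
\end{itemize}
Self-simulation itself goes back to G\'acs \cite{Ga} and to Durand, Romashchenko and Shen \cite{DRS}. We prove everything that we need about the tower.

What is new here is that our rules change length, and that one letter can stand for a block encoding its own counterpart at the next level. Such a letter is equal to arbitrarily long words. Since classes can then be infinite and there is no grading, both injectivity and the control of powers need new arguments; these occupy Section~\ref{S5}.

We use the word basis of \cite[Theorem 2.4]{BK}, whose proof does not need the relations to preserve length. A \emph{chain} is a sequence of applications of rules, in either direction, to factors of a word. The \emph{class} of a word consists of the words joined to it by chains.

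\begin{lemma}\label{Lbasis}
In the semigroup presented by a rule system, a word is zero if and only if some word in its class has a killed factor. Two nonzero words are equal if and only if they lie in the same class.
\end{lemma}

\begin{proof}
Take the free $\mathbb Z$-module on the classes containing no word with a killed factor, including the class of the empty word. Let a letter $a$ send the class of $w$ to the class of $aw$ if the latter is a basis element, and to $0$ otherwise. The defining relations hold on this module. Acting on the empty word shows that the surviving classes are distinct and nonzero. The other implications are clear.
\end{proof}

\section{A tower of rule systems}\label{S3}

Fix $P$ as in Theorem~\ref{TA}. List its elements, with repetitions, as $e_1,e_2,\dots$, by listing $0$ and all words in the generators. The true equations of the forms
\[
e_ie_j=e_k,\qquad e_i=e_j,\qquad e_i=0
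\]
are then enumerated by an algorithm. Call such an equation \emph{known at level $m$} if its indices are at most $m$ and it appears within $m$ steps.

For each large integer $m$ we define a rule system, with semigroup $S_m$. Put
\[
m'=m^2,\qquad L=2^m,\qquad q=L/4,\qquad n=4m'.
\]
The alphabet $\Sigma_m$ consists of the binary strings of length $4m$ that end in $1$. A word $w$ of length one or two over $\Sigma_{m'}$ has a \emph{code} $[w]\in\{0,1\}^{2n}$, obtained by padding it on the right with zeros.

A letter of level $m'$ will be written in a \emph{block} of $L$ letters of level $m$. A machine works on two adjacent blocks, whose \emph{positions} are $0\leqslant o<2L$. The \emph{address} of $o$ is its residue modulo $L$. We distinguish
\begin{itemize}
\item \emph{palette} addresses, in $[q,2q)$, and \emph{data} addresses, in $[L-n,L)$;
\item \emph{guess} positions, in $[1,2n]$, and \emph{scratch} positions, in $(2n,q)$.
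\end{itemize}
\medskip

\noindent\textbf{Step 1: the program.}
Let $E$ be a Turing machine, to be chosen in Step 4. Write $U$ for the $2n$ bits in the data positions and $V$ for those in the guess positions. Let $f,g$ be the first two output bits of $E$ after $\lfloor L^{1/3}\rfloor$ steps on the input $(E,1^{m'},U,V)$.

The table of this computation is evaluated by the usual grid-shaped Boolean circuit, with $O(L^{2/3})$ gates. Following Bennett \cite{Be}, give each gate its own scratch position and add its value to that position modulo $2$. This gives a sequence $C$ of reversible operations. Starting from zero scratch, $C$ writes $f$ and $g$ in the scratch, and $C^{-1}$ erases everything again. With one more scratch bit $b$, our program is
\[
C;\quad \text{test }f;\quad b\gets b+g;\quad C^{-1};\quad
\text{swap $U,V$ if $b=1$};\quad C;\quad b\gets b+g;\quad C^{-1}.
\]
The test changes nothing, and is said to \emph{fail} if $f=1$. The swap is made one pair of bits at a time.

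So the program is a list of $\gamma$ instructions, each of which is the test or an invertible operation on the bits in at most three positions. For $m$ large relative to $E$, it fits in the scratch and $\gamma\leqslant q$. Since the circuit is a grid, $\gamma$ and the $j$th instruction can be computed in time polynomial in $m$, for fixed $E$.

A head will perform each instruction in one round trip. Its \emph{clock} takes values modulo $T=\gamma(4L-2)\leqslant L^2$. If $t=(4L-2)j+i$ with $0\leqslant j<\gamma$ and $0\leqslant i<4L-2$, then $t$ belongs to \emph{round} $j$, and the head is at position $o(t)=|2L-1-i|$.\medskip

\noindent\textbf{Step 2: the letters.}
These are listed in Table~\ref{Tab}. Every letter other than a tail also has a \emph{content}. At a palette address this is a \emph{colour} in $\{0,\dots,q-1\}$, and elsewhere it is a bit. The \emph{blank} content is the colour $c$ at address $q+c$, and the bit $0$ elsewhere.

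\begin{table}[ht]
\begin{tabular}{|l|c|l|}
\hline
Name & Symbol & Range\\ \hline
idle letter & $\circ_o$ & $0\leqslant o<L$\\
tail & $\sigma_{i,o}$ & $0\leqslant o<L$, \ $1\leqslant i\leqslant m$\\ \hline
left wing & $\lw_o$ & $0\leqslant o<2L-1$\\
right wing & $\rw_o$ & $0<o<2L$\\ \hline
frontier & $\bullet_o$ & $0\leqslant o<2L$\\
bud & $\diamond_o$ & $L\leqslant o<2L$\\
head & $h_{t,\rho}$ & clock $t$, register $\rho\in\{0,1\}^3$, position $o(t)$\\ \hline
\end{tabular}
\caption{The letters of level $m$.}\label{Tab}
\end{table}

Frontiers, buds and heads are \emph{active}. Wings and active letters are \emph{claimed}. The tail $\sigma_i:=\sigma_{i,0}$ is a \emph{seed}, and $\sigma_i'$ denotes the corresponding seed of level $m'$.

One convention is essential. \emph{An idle letter or a wing at a palette address does not record its exact position}, but only whether it lies in $[q,2q)$ or in $[L+q,L+2q)$. Thus several symbols in the table denote the same letter. We state rules and conditions with exact positions, and they apply to given letters if they apply for some choice of exact positions.

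Each letter is named by an element of $\Sigma_m$, by writing its fields in a fixed binary format. For $a\in\Sigma_{m'}$ define the block
\[
\phi(a)=\circ_0\circ_1\cdots\circ_{L-1},
\]
with the bits of $a$ at the data addresses and blank contents elsewhere. Extend $\phi$ to words.

A claimed letter is \emph{left-linked} if $o>0$. A wing or head is \emph{right-linked} if $o<2L-1$. No other letter is linked. A pair $ab$ is \emph{compatible} in the following two cases.
\begin{enumerate}
\item[(C1)] $a$ is right-linked, $b$ is left-linked, and the position of $b$ is one more than that of $a$. Moreover, exactly one of ``$a$ is a left wing'' and ``$b$ is a right wing'' holds.
\item[(C2)] $a$ is not right-linked and $b$ is not left-linked. The address of $b$ is $0$ if $a$ is a bud or a tail, and otherwise is one more than that of $a$, modulo $L$.
\end{enumerate}
A letter is \emph{initial} if it has address $0$ and is not left-linked. It is \emph{final} if it is not right-linked and is a bud, a tail, or has address $L-1$. In a compatible pair $ab$, the letter $a$ is final if and only if $b$ is initial.

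A \emph{palette} is a maximal factor of coloured letters. A \emph{run} is a maximal factor of claimed letters joined as in (C1). In a word with compatible neighbours that starts with an initial letter and ends with a final one, each run starts at position $0$ and has one of the forms
\[
\lw\cdots\lw\,\bullet,\qquad \lw\cdots\lw\,\diamond,\qquad \lw\cdots\lw\,h\,\rw\cdots\rw .
\]
A run of the last form ends at position $2L-1$.\medskip

\noindent\textbf{Step 3: the rules.}
Contents stay in place unless we say otherwise.
\begin{enumerate}
\item[(R1)] \emph{Start:} $\circ_0=\bullet_0$.
\item[(R2)] \emph{Claim:} $\bullet_o\,\circ_{(o+1)\bmod L}=\lw_o\,\bullet_{o+1}$ for $o<2L-1$. If $o+1$ is a guess position, the idle letter has bit $0$ and the new frontier may have either bit.
\item[(R3)] \emph{Grow:} $\bullet_{L-1}=\lw_{L-1}\,\diamond_L$, and $\diamond_o=\lw_o\,\diamond_{o+1}$ for $L\leqslant o<2L-1$. The new bud is blank.
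\item[(R4)] \emph{Launch:} $\bullet_{2L-1}=h_{0,0}$ if the bit is $1$, and $\diamond_{2L-1}=h_{0,0}$ if the bit is $0$.
\item[(R5)] \emph{Step:} with $o=\max(o(t),o(t+1))$,
\[
\lw_{o-1}\,h_{t,\rho}=h_{t+1,\tilde\rho}\,\rw_o\qquad\text{or}\qquad
h_{t,\rho}\,\rw_o=\lw_{o-1}\,h_{t+1,\tilde\rho},
\]
according as $o(t)=o$ or $o(t)=o-1$. Consider the instruction of the round containing $t$. If $o(t)=0$, this instruction is first applied to the register. Then, if $o$ is the $k$th position named by the instruction, the bit at $o$ is exchanged with the $k$th bit of the register.
\item[(R6)] \emph{Shuffle:} two coloured letters forming a compatible pair may exchange colours.
\item[(R7)] \emph{Expand:} if $\phi(\sigma_i')=b_0\cdots b_{L-1}$, then $\sigma_{i,o}=b_o\,\sigma_{i,o+1}$ for $o<L-1$, and $\sigma_{i,L-1}=b_{L-1}$.
\item[(R8)] \emph{Seed rules:} $\sigma_i\sigma_j=\sigma_k$ and $\sigma_i=\sigma_j$, whenever the corresponding equation in $P$ is known at level $m$.
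\end{enumerate}
Each step (R5) acts bijectively on the contents and the register. A full round loads the named bits into the register, operates on them, and puts them back. It therefore performs its instruction and restores the register.

The killed words are:
\begin{enumerate}
\item[(K1)] strings that name no letter, incompatible pairs, and compatible pairs of equal colour;
\item[(K2)] idle letters with bit $1$ at a non-data address, idle letters with bit $0$ at address $L-1$, buds with bit $1$, and heads $h_{0,\rho}$ with $\rho\neq0$;
\item[(K3)] heads at position $0$ in the round of the test whose first register bit is $1$;
\item[(K4)] seeds $\sigma_i$ such that $e_i=0$ is known at level $m$.
\end{enumerate}
\medskip

\noindent\textbf{Step 4: the choice of $E$.}
So far we have a rule system for every machine $E$ and every sufficiently large $m$. There is a single Turing machine $E_0$ which, on input $(E,1^m,U,V)$, decides two things about that system:
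\begin{itemize}
\item whether $U$ is the code of a killed word;
\item whether $U$ and $V$ are the codes of the two sides of a rule, in either order.
\end{itemize}
For fixed $E$, it takes time polynomial in $m$. Indeed, it only compares and modifies fields, computes one instruction of the program and the name of one seed $\sigma_i'$, and runs the enumeration of equations for $m$ steps.

Now take $E=E_0$. Choose $m_0$ so that for all $m\geqslant m_0$ the system is defined, and $E_0$ halts on each input $(E_0,1^{m'},U,V)$ within $\lfloor 2^{m/3}\rfloor$ steps. Then $f$ and $g$ answer the two questions at level $m'$. As $g$ is symmetric in $U$ and $V$, the bit $b$ returns to $0$, and we obtain:

\begin{lemma}\label{Lprog}
Run the program of level $m\geqslant m_0$ with zero scratch. The test fails if and only if $U$ is the code of a killed word of level $m'$. At the end the scratch is zero. The strings $U,V$ have been swapped if they code the two sides of a rule of level $m'$, and are unchanged otherwise. In particular, the program acts as an involution on the pairs $(U,V)$.\qed
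\end{lemma}

\section{Encoding and decoding}\label{S4}

Call an application of (R1)--(R5) from left to right a \emph{forward move}, except for the \emph{closing step} from clock $T-1$ to clock $0$.

\begin{lemma}\label{Lhom}
The map $\phi$ induces a zero-preserving homomorphism $S_{m'}\to S_m$, and $\phi(\sigma_i')=\sigma_i$ for $i\leqslant m$.
\end{lemma}

\begin{proof}
Let $|w|\in\{1,2\}$ and let $V$ be any string of $2n$ bits. Start at the first letter of $\phi(w)$ and claim the first block, writing $V$ in the guess positions. Then claim the second block if $|w|=2$, or grow a blank one if $|w|=1$, and launch. The result has clock $0$, zero register, zero scratch, data $[w]$ and guess $V$. Denote it by $H(w,V)$.

If $w$ is killed, stepping forward reaches a letter (K3). If $w=\tilde w$ is a rule, then $T$ steps lead from $H(w,[\tilde w])$ to $H(\tilde w,[w])$, so $\phi(w)=\phi(\tilde w)$. The last assertion is (R7).
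\end{proof}

The next lemma describes all words that can be reached from an encoded word.

\begin{lemma}\label{Lreg}
There is a set of \emph{regular} words over $\Sigma_m$, closed under the rules, and a map $\delta$ from regular words to words over $\Sigma_{m'}$, such that:
\begin{enumerate}
\item Each $\phi(w)$ is regular, with $\delta(\phi(w))=w$. Each word in seeds is regular, and $\delta$ replaces its letters $\sigma_i$ by $\sigma_i'$.
\item One application of a rule to a regular word $W$ changes $\delta(W)$ by at most one application of a rule. An application of \textup{(R7)} does not change $\delta(W)$.
\item If a regular word $W$ has a killed factor, so does $\delta(W)$.
\end{enumerate}
Consequently $\phi:S_{m'}\to S_m$ is injective.
\end{lemma}

\begin{proof}
Given $W$, expand all its tails by (R7) and then sort the colours in each palette. Call $W$ regular, with $\delta(W)=w$, if the result can be reached from $\phi(w)$ by forward moves.

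Consider a word so reached. Each run has been built by its own moves, which involve no letter outside it. The letters outside the runs are untouched letters of $\phi(w)$. Exact positions can be assigned consistently, so neighbours are compatible, and a palette with $j$ letters has the colours $0,\dots,j-1$. The active letter of a run determines which move was made last, and that move can be reversed in only one way. Undoing the moves therefore recovers $\phi(w)$. So $\delta$ is well defined, and (1) holds.

Rules (R6) and (R7) do not change the expanded and sorted word. Rules (R1), (R2), (R4) and (R5) ignore colours, while (R3) can only add or remove the largest colour of a palette, at its right end. So these five rules commute with expanding and sorting. Hence forward moves and their reverses preserve regularity and $\delta$. Two cases remain.

\emph{The closing step.} Up to colours, a run containing a head comes from some $H(w_0,V)$, where $w_0$ is the corresponding factor of $\delta(W)$. By Lemma~\ref{Lprog}, the closing step produces either $H(w_0,V)$, or $H(w_1,[w_0])$ with $w_0,w_1$ the two sides of a rule. The other runs are unaffected. So the new word is regular, and $\delta$ changes by at most this rule. The reverse of the closing step behaves in the same way, because the program is an involution.

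\emph{A seed rule.} A seed in $W$ expands to an untouched block $\phi(\sigma_i')$. So (R8) preserves regularity and changes $\delta$ by the corresponding rule of level $m'$.

This proves closure and (2). By the description above, a regular word has no factor (K1) or (K2). A factor (K3) means that the test fails on some $[w_0]$, so that the factor $w_0$ of $\delta(W)$ is killed. A factor (K4) gives a killed seed in $\delta(W)$. This proves (3). Injectivity follows by applying $\delta$ to chains and using Lemma~\ref{Lbasis}.
\end{proof}

We must also understand words that do not come from any encoding. A \emph{piece} is a nonzero word that starts with an initial letter, has no other initial letter, and ends with a final letter. It is \emph{long} if it contains a palette with $q$ letters, and \emph{short} otherwise. A nonzero word that starts with an initial letter and ends with a final one is a product of pieces. A piece containing a seed consists of that seed alone.

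\begin{lemma}\label{Lpiece}\hfill
\begin{enumerate}
\item A nonzero word in which no letter after the first is initial has at most $2L$ letters, all distinct.
\item Every piece equals $\phi(w)$ in $S_m$ for some $w$ of length one or two. For a short piece, $w$ can be taken to be a seed.
\end{enumerate}
\end{lemma}

\begin{proof}
In a nonzero word the colours of a palette are distinct, since otherwise (R6) produces a pair (K1).

(1) A non-initial letter of address $0$ has position $L$. It is preceded by linked letters of positions below $L$, going back to an initial letter or to the start of the word. So the word crosses at most one block boundary, and the letters on the two sides of it are different. Within a block the addresses increase, except in the palette, where the colours are distinct. The claim follows.

(2) We transform the piece by rules. Every word obtained is nonzero, so it has no killed factor, and it still starts with an initial letter and ends with a final one. In particular, a linked letter always has the neighbour that (C1) prescribes. The piece has at most one run. First expand the tail, if there is one.

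If there is a bud, grow it to position $2L-1$ and launch it. If there is now a head, step forward until it has made a full sweep from position $2L-1$ to position $0$. Each step passes one letter, so the word has exactly $2L$ letters and each palette has exactly $q$. Sort both palettes. Then step back to clock $0$, where the register is zero by (K2), and undo (R4), (R3), (R2) and (R1) as appropriate. Each bud met on the way is blank, by (K2) and the sorting, so this is always possible. We reach one or two idle blocks with sorted palettes of $q$ letters.

If there is no bud or head, retract the frontier, if any. We reach one or two idle blocks, whose palettes have unknown lengths. In each block, start a frontier and claim up to position $L-1$; compatibility guarantees that each claim is available. This shows that the palette has $q$ letters. Retract the frontier and sort the palette.

In both cases (K2) shows that each resulting block is $\phi(a)$ for some $a\in\Sigma_{m'}$.

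Finally, these operations do not change the length of the first palette, unless the first block ends in a tail $\sigma_{i,o}$ with $o<2q$. So a short piece is a single block ending in such a tail. This tail supplies all the data bits, and they are never altered. Hence $w=\sigma_i'$.
\end{proof}

Replacing each piece by its word $w$ will be called \emph{decoding}. A long piece has at least $q$ non-seed letters and decodes to at most two letters, while a short piece decodes to a seed. Therefore:
\begin{equation}\label{Edrop}
\text{decoding lowers the number of non-seed letters, unless this number is $0$.}
\end{equation}

\section{Proof of Theorem~\ref{TA}: the embedding and its powers}\label{S5}

Put $m_{k+1}=m_k^2$ and $S=S_{m_0}$. This is a finitely presented semigroup. By Lemma~\ref{Lreg} we may regard each $S_{m_k}$ as a subsemigroup of $S$, with the same zero. The seeds $\sigma_i$ of all levels $m_k\geqslant i$ are then one element of $S$, and a word over $\Sigma_{m_0}$ representing it can be computed from $i$. Every true equation is known at some level, so $e_i\mapsto\sigma_i$ is a zero-preserving homomorphism $P\to S$.\medskip

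\noindent\textbf{Step 1: injectivity.}
For a word $W$ in seeds, let $\overline W\in P$ be the corresponding product of the $e_i$. By Lemma~\ref{Lbasis} it suffices to prove the following.

\emph{Suppose that, at some level, a chain of length $d$ leads from a word $W$ in seeds to a word $W_1$. If $W_1$ is a word in seeds, then $\overline{W_1}=\overline W$. If $W_1$ has a killed factor, then $\overline W=0$.}

We use induction on $d$, for all levels at once. If $d=0$, note that any two seeds are compatible, so a killed factor is of type (K4) and $\overline W=0$.

Let $d>0$. Only (R7) and (R8) apply to a word in seeds. If the chain starts with (R8), this preserves $\overline W$, and we apply the induction hypothesis to the rest of the chain. If it starts with (R7), apply $\delta$ to the whole chain. By Lemma~\ref{Lreg} we get a chain of length at most $d-1$ at the next level. It starts from the same word in seeds, and its last word inherits the relevant property of $W_1$. The induction hypothesis applies again.

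From now on we regard $P$ as a subsemigroup of $S$.\medskip

\noindent\textbf{Step 2: words between seeds.}
\emph{If $s$ is a seed, $y$ is a word of the same level ending in a seed, and $sy\neq0$, then $y\in P$.}

This is clear if $y$ consists of seeds. Otherwise, $y$ starts with an initial letter because it follows $s$, so $y$ is a product of pieces. Decoding $s$ and $y$ gives the same situation at the next level, with the same elements of $S$. By \eqref{Edrop} we may conclude by induction.\medskip

\noindent\textbf{Step 3: cyclic words.}
Write $x\to_\ell y$ if there are $\alpha,\beta\in S^1$ with $x^{j+\ell}=\alpha y^j\beta$ for all $j\geqslant1$. The indices add under composition, $x\to_\ell y$ implies $x\to_{\ell+1}y$, and $uv\to_1vu$.

Let $z$ be a word with $z^2\neq0$, and read it cyclically. By Lemma~\ref{Lpiece}(1) it has an initial letter. Call the gaps before initial letters \emph{cuts}. They divide the cyclic word into pieces, each of which is a factor of $z^2$. We claim:
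\begin{equation}\label{Eend}
\text{if $z$ contains a seed or $|z|\leqslant2$, then $z\to_1y$ for some $y\in P$.}
\end{equation}
If $z$ contains a seed $s$, let $y$ be a cyclic shift of $z$ ending in $s$. Then $sy$ is a factor of $z^2$, and Step 2 applies. If $|z|\leqslant2$, let $y$ be a cyclic shift starting at a cut. All its pieces are short, so it equals a product of seeds.\medskip

\noindent\textbf{Step 4: arbitrary elements.}
Let $x\in S$. If $x^4=0$, take $y=0$. So assume $x^4\neq0$. Then $x\to_\ell z$ with $\ell\leqslant2$ implies $z^2\neq0$.

Shifting to a cut and decoding, level after level, would raise the index $\ell$ each time. To avoid this, we keep track of the part of the cyclic word that straddles the ends of $x$. Call a pair $(\pi,\mu)$ of words of one level, not both empty, \emph{good} if
\begin{itemize}
\item there are $\alpha,\beta\in S^1$ with $x=\alpha\mu\beta$ and $\beta\alpha=\pi$; and
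\item $|\pi|\leqslant4$, or $\pi\mu$ contains a seed.
\end{itemize}
Then $x^{j+1}=\alpha\mu(\pi\mu)^j\beta$, so $x\to_1\pi\mu$. Good pairs exist, with $\pi$ empty. Choose one for which $\pi\mu$ has the fewest non-seed letters. If $\pi\mu$ contains a seed, we are done by \eqref{Eend}. So assume it does not, whence $|\pi|\leqslant4$.

Suppose that the cyclic word $\pi\mu$ has a cut inside $\mu$ or at an end of $\mu$. Split $\mu=\mu_1\mu_2\mu_3$ at the first and last such cuts. Decode $\mu_2$ to $\tilde\mu$, and $\mu_3\pi\mu_1$ to $\tilde\pi$. The first condition holds for $(\tilde\pi,\tilde\mu)$, with $\alpha\mu_1$ and $\mu_3\beta$ in place of $\alpha$ and $\beta$.

For the second condition, suppose that $\tilde\pi$ has no seed. Then all pieces of $\mu_3\pi\mu_1$ are long. The cuts interior to this word lie strictly inside $\pi$, so there is at most one of them. Hence there are at most two pieces, and $|\tilde\pi|\leqslant4$. Thus $(\tilde\pi,\tilde\mu)$ is good, and \eqref{Edrop} contradicts minimality.

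So all cuts lie strictly inside $\pi$. Shift $\pi\mu$ to a cut and decode it, obtaining a word $z$ with $x\to_2z$. If $z$ has no seed, then all the pieces were long, so there was only one cut and $|z|\leqslant2$. In either case \eqref{Eend} gives $x\to_3y$ with $y\in P$.\qed

\begin{proof}[Proof of Corollary~\ref{Cor}]
In Theorem~\ref{TA}, $y^a=y^{a+b}$ implies $x^{a+3}=x^{a+b+3}$, and $y^a=0$ implies $x^{a+3}=0$. This gives the ``if'' part of (1), after adjoining a zero in the periodic case. The converse holds because a finitely generated subsemigroup of a finitely presented semigroup is recursively presented.

For (2), list all recursively enumerable presentations on finitely many generators, and add to each all instances of the given identity. Adjoin a zero to each resulting semigroup in the periodic case. Let $P$ be their union with the zeros identified and all products between different members equal to $0$. Then $P$ has a recursively enumerable presentation and satisfies the identity, so Theorem~\ref{TA} applies.
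\end{proof}

\section{Proof of Theorem~\ref{TB}: nilpotence of matrices}\label{S6}

Fix a recursively enumerable set $K$ of positive integers that is not recursive. Let $P$ be generated by $e_1,e_2,\dots$, with all products zero and with $e_i=0$ for $i\in K$. Let $S$ be the semigroup constructed above. It satisfies $x^5=0$ by Theorem~\ref{TA}, and $\sigma_i=0$ if and only if $i\in K$. This proves (1) and (2).

For (3) we adapt the matrix argument of \cite{OA}, using a variable $\tau$ to make up for the lack of a grading. Let $\bk$ be a commutative ring of prime characteristic $p$. A matrix of \emph{level $m$, size $D$ and degree at most $d$} is a sum
\[
Y=\sum_{1\leqslant|w|\leqslant d}Y_w\,w,\qquad Y_w\in M_D(\bk),
\]
over words in $\Sigma_m$, regarded as a matrix over $\bk_0[S_m]$. It is \emph{linear} if $d=1$. For a linear matrix $X$ we write $X_{a_1\cdots a_N}=X_{a_1}\cdots X_{a_N}$.\medskip

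\noindent\textbf{Step 1: linearization.}
\emph{For $Y$ as above there is a linear matrix $X$ over $\bk[\tau]$, of the same level and of size $D\sum_{i<d}|\Sigma_m|^i$, whose nilpotence implies that of $Y$.}

Index the blocks of $X$ by the words $v$ of length less than $d$. Let the $(v,va)$ block be $aI$, let the $(v,\emptyset)$ block be $\tau\sum_aY_{va}\,a$, and let the other blocks be zero. The $(\emptyset,\emptyset)$ block of $X^N$ is the sum of the terms
\[
\tau^j\,Y_{w_1}\cdots Y_{w_j}\,w_1\cdots w_j\qquad\text{with }|w_1|+\dots+|w_j|=N.
\]
Suppose it vanishes for all $N\geqslant N_0$. Summing the coefficients of $\tau^{N_0}$ over these $N$ gives $Y^{N_0}=0$.\medskip

\noindent\textbf{Step 2: passing to the next level.}
\emph{For a linear matrix $X$ of level $m$ and size $D$ there is a matrix $Y$ over $\bk[\tau]$, of level $m'$, size $D$ and degree at most $2$, whose nilpotence implies that of $X$.}

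By Lemma~\ref{Lpiece} there are finitely many pieces $B$, and we may choose $Y$ with
\[
\phi(Y)=\sum_B\tau^{|B|}X_B\,B.
\]
Cut a nonzero word of length $N>2L$ before each initial letter. This writes it uniquely as $uB_1\cdots B_jv$, where the $B_i$ are pieces, $u$ is possibly empty and has no initial letter, $v$ has an initial letter in its first place only, and $|u|,|v|\leqslant2L$. Conversely, any such product is cut in exactly this way. So $X^N$ is the coefficient of $\tau^N$ in
\[
\Bigl(\sum_u\tau^{|u|}X_u\,u\Bigr)\Bigl(\sum_{j\geqslant0}\phi(Y)^j\Bigr)\Bigl(\sum_v\tau^{|v|}X_v\,v\Bigr).
\]
If $Y$ is nilpotent, this is a polynomial in $\tau$, so $X$ is nilpotent.\medskip

\noindent\textbf{Step 3: cancellation.}
\emph{A matrix $Y$ of level $m$, size $D$ and degree at most $2$ is nilpotent if $q=2^{m-2}\geqslant8pD^2$.}

Put $r=pD^2$. For any $D\times D$ matrices $M_1,\dots,M_r$ over $\bk$ we have
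\begin{equation}\label{Esym}
\sum_{\theta\in\mathfrak S_r}M_{\theta(1)}\cdots M_{\theta(r)}=0.
\end{equation}
Indeed, by multilinearity we may take the $M_i$ to be matrix units. One unit then occurs at least $p$ times, so the sum is divisible by $p!$.

Let $j>6L$ and expand $Y^j$ as a sum over sequences $(w_1,\dots,w_j)$ of words of length one or two. Consider a sequence with $w_1\cdots w_j\neq0$. By Lemma~\ref{Lpiece}(1), this word contains two consecutive pieces. They are not both short, because a product of two seeds is zero. So the word contains a palette with $q$ letters, at most one of them active. Hence it has $q/2$ consecutive inactive coloured letters that differ only in colour. These cover at least $q/4-1\geqslant r$ consecutive terms $w_i$.

Take the leftmost window of $r$ consecutive terms all of whose letters are inactive, coloured, and the same apart from colour. Permuting the terms in this window does not change the element $w_1\cdots w_j$, by (R6), and it does not move the leftmost window. The $r$ terms are distinct, since their colours are. So the sequences with nonzero product fall into orbits of size $r!$, and each orbit contributes zero by \eqref{Esym}. Thus $Y^j=0$.\medskip

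\noindent\textbf{Step 4.}
Start with any square matrix over $\bk_0[S]$. Step 1 reduces its nilpotence to that of a linear matrix of level $m_0$ and some size $D_0$. Now alternate Steps 2 and 1, adjoining a new variable each time. At level $m_{k+1}$ we reach a matrix of degree at most $2$ and of size
\[
D_k=D_0\prod_{i=1}^k(1+|\Sigma_{m_i}|)\leqslant D_0\,2^{8m_k}.
\]
At that level $q=2^{m_k^2-2}$, which exceeds $8pD_k^2$ for large $k$. Step 3 now gives (3).

Finally, $(\F_p)_0[S]$ has the same finite presentation as $S$, and a word is zero in it exactly when it is zero in $S$.\qed

\section{Proof of Theorem~\ref{TC}: Steinberg groups}\label{S7}

For a unital ring $\Lambda$, the Steinberg group $\St_5(\Lambda)$ has generators $x_{ij}(\lambda)$, for $1\leqslant i\neq j\leqslant5$ and $\lambda\in\Lambda$. The relations are
\begin{gather*}
x_{ij}(\lambda)x_{ij}(\nu)=x_{ij}(\lambda+\nu),\qquad
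[x_{ij}(\lambda),x_{jk}(\nu)]=x_{ik}(\lambda\nu)\quad(i\neq k),\\
[x_{ij}(\lambda),x_{kl}(\nu)]=1\quad(j\neq k,\ i\neq l).
\end{gather*}
It maps to $GL_5(\Lambda)$ by sending the generators to elementary matrices. We use $K_2(\F_p)=0$ and three published results, none of which requires $\Lambda$ to be commutative.
\begin{enumerate}
\item[(F1)] If $\Lambda$ is a finitely presented ring, then $\St_5(\Lambda)$ is finitely presented \cite[Theorem 3]{KM}.
\item[(F2)] If $\Lambda$ is local, and hence of stable rank one, the kernel of $\St_5(\Lambda)\to GL_5(\Lambda)$ maps isomorphically onto $K_2(\Lambda)$ \cite{vdK,ST}.
\item[(F3)] If $\Lambda$ is an $\F_p$-algebra, the kernel $NK_2(\Lambda)$ of the map $K_2(\Lambda[\xi])\to K_2(\Lambda)$ given by $\xi\mapsto0$ is a $p$-primary torsion group \cite{We1}.
\end{enumerate}

Let $S$ be as in Theorem~\ref{TB}, let $A=(\F_p)_0[S]$, and let $R=\F_p\oplus A$. Define $G$ to be the kernel of the map $\St_5(R)\to SL_5(\F_p)$ induced by $R\to R/A$.\medskip

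\noindent\textbf{Step 1: finite presentation and the word problem.}
The ring $R$ is finitely presented, so $\St_5(R)$ is finitely presented by (F1). Given a word $w$ over $\Sigma_{m_0}$, the commutator relations express $x_{12}(w)$ effectively in terms of the finitely many elements $x_{ij}(a)$ with $a\in\Sigma_{m_0}$. Its image in $GL_5(R)$ shows that $x_{12}(w)=1$ if and only if $w=0$ in $S$. So $\St_5(R)$ has unsolvable word problem. Both properties pass to the finite-index subgroup $G$.\medskip

\noindent\textbf{Step 2: torsion.}
The ring $R$ is not graded by word length, so we pass to a graded cover, which need not be finitely presented. Let $\tilde A\subset A[\tau]$ be the subalgebra generated by the elements $a\tau$ with $a\in\Sigma_{m_0}$, and put $\tilde R=\F_p\oplus\tilde A$. This ring is graded by the degree in $\tau$, and $\tau\mapsto1$ maps it onto $R$. Hence $G$ is a quotient of the kernel $\tilde G$ of $\St_5(\tilde R)\to SL_5(\F_p)$. It suffices to show that $\tilde G$ is a $p$-group.

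By Theorem~\ref{TB} with $\bk=\F_p[\tau]$, every matrix over $\tilde A$ is nilpotent. In particular, $\tilde R$ is local. An element $g\in\tilde G$ has image $1+N$ in $GL_5(\tilde R)$, with $N$ nilpotent. So for large $k$ the image of $g^{p^k}$ is $1+N^{p^k}=1$, and $g^{p^k}$ lies in $K_2(\tilde R)$ by (F2).

It remains to see that $K_2(\tilde R)$ is $p$-primary torsion. We use the standard homotopy for graded rings, as in \cite{We2}. Let $\eta:\tilde R\to\tilde R[\xi]$ multiply elements of degree $d$ by $\xi^d$. Composing $\eta$ with $\xi\mapsto0$ gives a map that factors through $\F_p$, so $\eta$ sends $K_2(\tilde R)$ into $NK_2(\tilde R)$. Composing $\eta$ with $\xi\mapsto1$ gives the identity, so this map on $K_2$ is injective. Now (F3) completes the proof.\qed

\end{document}
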